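\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Pt}{\mathcal{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\brak}[1]{\langle #1\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Optimal spectral gaps and relaminarization in the inviscid limit for the randomly forced Navier--Stokes equations on the sphere}
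\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the two-dimensional Navier--Stokes equations on the sphere, with ordinary viscosity and no truncation, driven by a nondegenerate Ornstein--Uhlenbeck force. We prove exponential convergence to equilibrium in weighted total variation, with constants that remain bounded as the amplitude of the force tends to infinity. Equivalently, in fluctuation-dissipation scaling with viscosity $\eps$, the spectral gap is of order $\eps$, which is optimal. This is an infinite-dimensional counterpart, for forces correlated on the viscous time scale, of a finite-dimensional theorem of Bedrossian and Liss. The main step is a stability theorem with no viscosity-dependent threshold: all solutions in a fixed $L^2$ neighborhood of a certain vortex become axisymmetric up to $O(\eps)$ within one viscous time. It is proved by iterating Arnold's functional and a commutator inequality around a profile that is corrected at each step. It also implies that every inviscid limit of the stationary measures gives positive mass to nonzero steady Euler flows.
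\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}

This paper determines the dependence on the Reynolds number of the mixing rate of a randomly forced two-dimensional fluid. On the unit sphere $S^2\subset\R^3$, and for $0<\eps\le1$, we consider
\begin{align}
\partial_t\omega+\eps^{-1}B(\omega,\omega)&=\Delta\omega+f, \label{eq:NS}\\
df&=-\Lambda(f-f_\circ)\,dt+Q\,dW. \label{eq:OU}
\end{align}
Here the vorticity $\omega$ and the force $f$ have mean zero, $B(v,w)=(x\times\nabla\Delta^{-1}v)\cdot\nabla w$, and $W$ is a cylindrical Wiener process. The mean force $f_\circ$ and the operators $\Lambda,Q$ do not depend on $\eps$.

Two familiar limits are contained in \eqref{eq:NS}. The function $\eps^{-1}\omega$ solves the Navier--Stokes equations with unit viscosity and force $\eps^{-1}f$. Thus $\eps^{-1}$ is the Grashof number and $\eps\to0$ is the large noise limit. On the other hand, $\omega^\eps(t)=\omega(\eps t)$ solves
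\begin{equation}\label{eq:FD}
\partial_t\omega^\eps+B(\omega^\eps,\omega^\eps)=\eps\Delta\omega^\eps+\eps f(\eps t).
\end{equation}
This is the inviscid limit in fluctuation-dissipation scaling: the fluctuating force is a white noise of strength $\sqrt\eps$, averaged over times of order $\eps^{-1}$. A rate $\gamma$ for \eqref{eq:NS} is a rate $\gamma\eps$ for \eqref{eq:FD}.

At fixed Reynolds number, unique ergodicity and exponential mixing for the two-dimensional equations are well understood. See \cite{FM,BKL,HM08,KS} for white forces and \cite{KNS,LXZ} for colored or localized ones. The usual source of irreducibility is an event on which the force is so weak that the solution enters a region where viscosity dominates. That region shrinks to the origin as $\eps\to0$, and the resulting rates are very poor; see \cite{Kup,BL}.

Bedrossian and Liss \cite{BL} obtained the optimal rate for a class of white-forced hypoelliptic systems in finite dimensions, including Galerkin truncations of Navier--Stokes. Elesaely, Herzog and Liss \cite{EHL} extended this to a broad class of conservative systems. Both works estimate densities with respect to Lebesgue measure, and their constants depend on the dimension. The infinite-dimensional problem is raised in \cite{BL} and described there as out of reach. Viscosity-independent rates are known for the Burgers equation \cite{BK}, but they rest on an $L^1$ contraction that Navier--Stokes lacks. Apart from cases where the stationary measure is an explicit Gaussian, we know of no published rate that is even polynomial in $\eps$ for the untruncated equations with Gaussian forcing. Below we prove the optimal rate for \eqref{eq:NS}--\eqref{eq:OU}.

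\subsection{Main results and discussion}

We write $\|\cdot\|$ and $\brak{\cdot,\cdot}$ for the norm and inner product of $L^2(S^2)$, and $\|w\|_k=\|(1-\Delta)^{k/2}w\|$. The mean-zero subspaces of $L^2$ and $H^k$ are $L^2_0$ and $H^k_0$. Generic constants, including those implicit in $\lesssim$, never depend on $\eps$.

\subsubsection{Assumptions on the force}

\begin{assumption}\label{as:reg}
We have $\Lambda=\lambda(-\Delta)^\beta$ with $\lambda>0$ and $0<\beta\le1$. Moreover, $f_\circ\in H^8_0$ and $Q:L^2_0\to H^8_0$ is Hilbert--Schmidt.
\end{assumption}

\begin{assumption}\label{as:nondeg}
For some $s\ge8$, the operator $Q$ has a bounded right inverse $Q^{-1}:H^s_0\to L^2_0$.
\end{assumption}

We take $\beta>0$ so that the force itself mixes in total variation. The pair $X=(\omega,f)$ is a Markov process on $\mathcal X=L^2_0\times H^8_0$ (see Appendix~\ref{sec:app}). We denote its semigroup by $\Pt^\eps_t$.

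\subsubsection{Uniform-in-$\eps$ relaminarization}

Let $z=x_3$. The role usually played by the origin will be played by the vortex
\begin{equation}\label{eq:vortex}
\Omega_*(z)=\frac{\alpha^2-1}{(\alpha-z)^2}-1,\qquad \alpha=\frac{11}{10},
\end{equation}
a steady Euler flow of Stuart type (cf.\ \cite{Cr}). Our first result is deterministic.

\begin{theorem}[Relaminarization]\label{thm:lam}
For every $D>0$ there are $\kappa,C>0$ with the following property. Let $\eps\in(0,1]$ and let $\omega$ solve \eqref{eq:NS} on $[0,4]$, where $f\in C([0,4];H_0^8)$ and
\[
\|\omega(0)-\Omega_*\|\le\kappa,\qquad \sup_t\|f+\Delta\Omega_*\|_8\le\kappa,\qquad \sup_t\|\partial_tf\|\le D.
\]
Then there are unit vectors $e(t)$ and functions $\Omega(t,\cdot)$ with $\|\Omega(t,\cdot)\|_{C^3[-1,1]}\le C$ such that
\[
\sup_{1\le t\le4}\|\omega(t,x)-\Omega(t,e(t)\cdot x)\|\le C\eps .
\]
\end{theorem}

The point is that $\kappa$ is independent of $\eps$, although the perturbation is only in $L^2$. Results on nonlinear enhanced dissipation in Sobolev spaces typically assume that the perturbation is smaller than a power of the viscosity \cite{BVW,Ga,LX}. The closest to ours is that of Lin and Xu \cite{LX}, who treat $L^2$ perturbations of Kolmogorov flow of size $O(\eps)$. Near Couette flow, a viscosity-independent size is allowed in Gevrey classes \cite{BMV}. For the linear theory on the sphere, see \cite{MM}. At our regularity one cannot expect nonlinear inviscid damping, because of cat's eye structures like those of Lin and Zeng \cite{LZ}. Theorem~\ref{thm:lam} says that viscosity removes all such structures in a bounded viscous time, even under a non-axisymmetric force of fixed size.

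\subsubsection{Geometric ergodicity and consequences}

Set $V(\omega,f)=\|\omega\|^2+\|f\|_8^2$ and $\|\Phi\|_V=\sup_{\mathcal X}|\Phi|/(1+V)$. The following is the main result.

\begin{theorem}[Uniform spectral gap]\label{thm:gap}
Under Assumptions~\ref{as:reg} and~\ref{as:nondeg}, $\Pt_t^\eps$ has a unique stationary measure $\mu_\eps$. There are $C,\gamma>0$ such that, for all $\eps\in(0,1]$, $t\ge0$ and measurable $\Phi$ with $\|\Phi\|_V<\infty$,
\begin{equation}\label{eq:gap}
\|\Pt^\eps_t\Phi-\mu_\eps(\Phi)\|_V\le Ce^{-\gamma t}\|\Phi-\mu_\eps(\Phi)\|_V .
\end{equation}
For no $\eps$ can \eqref{eq:gap} hold with $\gamma>2$. Hence the spectral gap of \eqref{eq:FD} is of exact order $\eps$.
\end{theorem}

In \cite{BL} the gap is derived from uniform pointwise bounds on the stationary density. Here even finite-dimensional marginals obey no such upper bound. Let $\mathcal S\subset L^2_0$ be the closed set of vorticities of norm at least one that are symmetric about some axis. These are steady Euler flows.

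\begin{theorem}[Laminar mass in the inviscid limit]\label{thm:mass}
Under the same assumptions there are $c,C>0$ such that
\[
\mu_\eps\{\operatorname{dist}_{L^2}(\omega,\mathcal S)\le C\eps\}\ge c\qquad\text{for all }\eps\in(0,1].
\]
The laws of $\omega$ under $\mu_\eps$ are tight in $L^2_0$, and every limit point $\mu_0$ as $\eps\to0$ satisfies $\mu_0(\mathcal S)\ge c$. In particular, the marginal of $\mu_0$ on the harmonics of degrees one and two is not absolutely continuous.
\end{theorem}

For a different kind of concentration, in inviscid limits of Galerkin models with added stirring, see Sznitman and Widmayer \cite{SW}.

\begin{remark}[What is not proved]
Theorem~\ref{thm:gap} does not cover the white-in-time, degenerate forces of \cite{BL}. White noise adds an It\^o correction of order one to \eqref{eq:arnold} below, and this stops our iteration. Nor do we treat the torus, which carries no monotone vorticity profile. Finally, the proof uses an event whose probability is independent of $\eps$ but may be very small, so it gives the scaling of the gap and not a realistic constant.
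\end{remark}

\subsection{Examples}

The assumptions hold for $Q=q(-\Delta)^{-s/2}$ with any $q>0$ and $s>9$. They also hold for anisotropic operators that multiply each harmonic of degree $l$ by a number comparable to $l^{-s}$. The fluctuations may therefore be arbitrarily weak relative to the mean force, have any finite degree of smoothness, and have an arbitrarily short fixed correlation time. The mean force $f_\circ$ is arbitrary, and no stability is assumed of the flow that it drives.

The viscous term in \eqref{eq:NS} comes from the Hodge Laplacian. The other common choice, $(\Delta+2)\omega$, leaves angular momentum undamped, and \eqref{eq:NS} is that model with the friction $-2\omega$ added.

\section{Outline}\label{sec:outline}

This section states the main lemmas and deduces \eqref{eq:gap} from them.

\subsection{Linearized problem}

Let $\phi$ be the longitude, so that $B(v,w)=\partial_\phi\psi\,\partial_zw-\partial_z\psi\,\partial_\phi w$ with $\psi=\Delta^{-1}v$. Let $\Pi$ be the average over $\phi$ and put $w_{\ne}=w-\Pi w$. We call $w$ \emph{zonal} if $w_{\neq}=0$. Note that $\Pi B(v,w)=0$ if $v$ or $w$ is zonal. Conservation of Casimirs and of angular momentum reads
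\begin{equation}\label{eq:cons}
\int Y(\omega)B(\omega,\omega)=0\quad(Y\text{ Lipschitz}),\qquad \int x\,B(\omega,\omega)=0 .
\end{equation}
Let $\HH$ be the orthogonal complement of $\{1,x_1,x_2,x_3\}$ in $L^2$, and let $\HH_{\ne}=\HH\cap\ker\Pi$.

On a time interval $I$ we use the norms
\[
\|w\|_{E(I)}=\sup_I\|w\|+\|w\|_{L^2(I;H^1)},\qquad |w|_I=\|w\|_{L^2(I;L^2)},
\]
and we write $\|w\|_E$ when $I$ is clear. Since $B(v,w)$ is a divergence, Ladyzhenskaya's inequality gives $\|B(v,w)\|_{-1}^2\lesssim\|v\|^2\|w\|\,\|w\|_1$. Hence
\begin{equation}\label{eq:bil}
\|B(v,w)\|_{L^2(I;H^{-1})}^2\lesssim\|v\|_E\|w\|_E\min\big(|v|_I\|w\|_E,\ \|v\|_E|w|_I\big)\le|I|^{1/2}\|v\|_E^2\|w\|_E^2 .
\end{equation}

A \emph{profile} is a mean-zero function $\Omega\in C^3[-1,1]$, identified with $\Omega(z)$ on $S^2$. Primes and $C^j$ norms of profiles refer to the variable $z$. The vorticity gradient and the angular velocity are
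\[
b=\Omega',\qquad U=-\frac1{1-z^2}\int_{-1}^z\Omega .
\]
Because $\Omega$ has mean zero, $\|U\|_{C^j}\lesssim\|\Omega\|_{C^j}$. The linearized Euler operator is
\[
L_\Omega w=B(\Omega,w)+B(w,\Omega)=\partial_\phi T_\Omega w,\qquad T_\Omega w=Uw+b\Delta^{-1}w .
\]
If $b>0$, integration by parts in $\phi$ gives
\begin{equation}\label{eq:skew}
\brak{L_\Omega v,w/b}=-\brak{v/b,L_\Omega w}.
\end{equation}
For $\Omega_*$ we have $U_*=(\alpha-z)^{-1}$ and $b_*=2(\alpha^2-1)(\alpha-z)^{-3}$. Let $\UU$ be the set of profiles with $\|\Omega-\Omega_*\|_{C^3}\le\kappa_0$. The absolute constant $\kappa_0$ is taken so small that $U,b\gtrsim1$ on $\UU$ and the next lemma holds.

\begin{lemma}[Stationary inequality]\label{lem:static}
If $\kappa_0$ is small, then uniformly in $\Omega\in\UU$, $\tau\in\R$ and complex-valued $w\in\HH_{\ne}\cap H^1$,
\begin{equation}\label{eq:static}
\|w\|\lesssim\|w\|_1^{7/8}\|(L_\Omega+i\tau)w\|_{-1}^{1/8}.
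\end{equation}
Moreover, $T_\Omega$ is invertible on $\HH_{\ne}$, and $T_\Omega^{-1}$ is bounded in the $L^2$ and $H^1$ norms uniformly in $\Omega\in\UU$.
\end{lemma}

A \emph{slow profile} on $I$ is a path $\Omega\in C(I;C^3)\cap C^1(I;C^1)$ with values in $\UU$ and $\|\partial_t\Omega\|_{C^1}\le C_0$. Here $C_0$ is an absolute constant, large enough to cover the paths constructed below.

\begin{lemma}[Space-time inequality]\label{lem:obs}
Let $\Omega$ be a slow profile and let $w\in C(I;\HH)\cap L^2(I;H^1)$ solve $\eps\partial_tw+L_{\Omega(t)}w=F$. Then
\[
|w_{\ne}|_I\lesssim\|w\|_E^{7/8}\big(\|F_{\ne}\|_{L^2(I;H^{-1})}+\sqrt\eps\,\|w\|_E\big)^{1/8}.
\]
\end{lemma}

Thus a small perturbation can carry non-zonal enstrophy only at small scales, where it dissipates quickly. The idea of combining a dissipation law with the absence of eigenfunctions comes from \cite{CKRZ,LX}. Our proof uses a positive commutator, a method applied to shear flows in \cite{GNRS}.

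\subsection{Nonlinear problem: relaminarization}\label{sec:outlam}

Perturbations $\eta$ of a profile will satisfy equations of the form
\begin{equation}\label{eq:eta}
\partial_t\eta+\eps^{-1}\big(L_\Omega\eta+B(\eta,\eta)\big)=\Delta\eta+Z\eta+S,
\end{equation}
where $Z(t)$ is the generator of a rotation and $S$ is a source. The whole singular term, including its nonlinear part, is removed by Arnold's functional \cite{Ar}. See \cite{CM} for this functional on the sphere and \cite{GS} for its use with viscosity.

\begin{lemma}[Viscous Arnold inequality]\label{lem:arnold}
Let $\Omega\in C(I;C^3)\cap C^1(I;C^1)$ be a path of profiles with $b>0$, and let $\eta$ solve \eqref{eq:eta}. There is an absolutely continuous function $\mathcal A(t)$, comparable to $\|\eta(t)\|^2$, with
\begin{equation}\label{eq:arnold}
\dot{\mathcal A}+c\|\eta\|_1^2\le C\|\eta\|^2+\brak{S,\eta/b}.
\end{equation}
The constants depend only on bounds for $\|1/b\|_{L^\infty}$, $\|\Omega\|_{C^2}$, $\|\partial_t\Omega\|_{C^1}$, $\|Z\|_{L^\infty}$ and $\|S\|_{L^\infty}$.
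\end{lemma}

We need Theorem~\ref{thm:lam} for forces that are It\^o processes.

\begin{definition}
An adapted solution $(\omega,f)$ of \eqref{eq:NS} on $[0,4]$ is \emph{$(\kappa,D)$-admissible} if $f$ is continuous in $H^8_0$, $df=f_1\,dt+f_2\,dW$ in $L^2$, and almost surely
\[
\|\omega(0)-\Omega_*\|\le\kappa,\qquad\sup_t\|f+\Delta\Omega_*\|_8\le\kappa,\qquad\sup_t\big(\|f_1\|+\|f_2\|_{HS}\big)\le D .
\]
\end{definition}

Fix such a solution, with $\kappa$ small. Lemma~\ref{lem:arnold} with $\Omega=\Omega_*$, $Z=0$ and $S=f+\Delta\Omega_*$ gives $\sup_t\|\omega-\Omega_*\|\lesssim\kappa$. By \eqref{eq:cons}, the angular momentum $M=\int x\,\omega$ satisfies
\begin{equation}\label{eq:M}
\dot M=-2M+\int xf .
\end{equation}
It stays within $C\kappa$ of $\int x\,\Omega_*$, which is a positive multiple of $e_3$. Let $O(t)$ be the rotation of smallest angle that sends $e_3$ to $M/|M|$. It is a smooth function of $M$, and $|O-\mathrm{Id}|\lesssim\kappa$. In the \emph{moving frame} $\tilde w(t,x)=w(t,O(t)x)$ we have
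\begin{equation}\label{eq:frame}
\partial_t\tilde\omega+\eps^{-1}B(\tilde\omega,\tilde\omega)=\Delta\tilde\omega+Z\tilde\omega+\tilde f,\qquad Z=(O^{-1}\dot Ox)\cdot\nabla .
\end{equation}
The skew matrix $O^{-1}\dot O$ is bounded, smooth in $M$ and affine in $f$. If $w$ is zonal, then $Zw$ is $\partial_zw$ times a combination of $x_1$ and $x_2$, so $\Pi Zw=0$.

A \emph{companion} of $\omega$ from a stopping time $\sigma$ is an adapted slow profile on $[\sigma,4]$ such that
\[
\partial_t\Omega=\Delta\Omega+\Pi\tilde f,\qquad\int z\,\Omega(\sigma)=|M(\sigma)| .
\]
By \eqref{eq:M}, the second identity persists for $t\ge\sigma$. Since $\int x\,\tilde\omega=|M|e_3$, the difference $\eta=\tilde\omega-\Omega$ takes values in $\HH$. It solves \eqref{eq:eta} with
\begin{equation}\label{eq:S}
S=\tilde f_{\ne}+Z\Omega .
\end{equation}
This source does not vanish with $\eps$. However, it varies slowly while the fluid rotates quickly, so it does almost no work.

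\begin{lemma}[Stability under forcing]\label{lem:stab}
Let $(\omega,f)$ be admissible, let $\sigma$ be a stopping time, and let $\Omega$ be an adapted slow profile on $[\sigma,4]$. Let $\eta$ be an adapted $\HH$-valued solution of \eqref{eq:eta}, with $Z$ and $S$ given by \eqref{eq:frame} and \eqref{eq:S}. Then for every $\delta\ge\eps$, outside an event of probability at most $e^{-\delta^2/\eps^2}$,
\[
\|\eta\|_{E([\sigma,4])}\le C_1\big(\|\eta(\sigma)\|+\delta\big),\qquad C_1=C_1(D).
\]
If $f_2=0$ there is no exceptional event.
\end{lemma}

Suppose that $\|\eta\|\le\delta$ at some time. By Lemmas~\ref{lem:stab} and~\ref{lem:obs}, after a further time $(\delta+\eps/\delta)^{1/8}$ the perturbation has come within $\delta/2$ of a zonal function of low degree. We absorb that function into the profile and repeat with $\delta/2$. Both the waiting times and the corrections are summable, and this gives the following.

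\begin{lemma}[Relaminarization for It\^o forces]\label{lem:lam}
For every $D$ there are $\kappa,C>0$ and $K_0\ge1$ such that, for all $\eps\in(0,1]$ and $K\ge K_0$, each $(\kappa,D)$-admissible solution has a companion $\Omega$ from time $1$ with
\[
\|\tilde\omega-\Omega\|_{E([1,4])}\le CK\eps
\]
outside an event of probability at most $3e^{-K^2}$. If $f_2=0$ there is no exceptional event.
\end{lemma}

Theorem~\ref{thm:lam} is the case $f_2=0$, $K=K_0$, with $e=M/|M|$.

\subsection{Coupling and the Harris theorem}

Two laminar solutions differ mainly by a zonal flow. The singular term does not act on this difference, so a control of bounded cost removes it. In Section~\ref{sec:coupling} we turn this observation into an exact coupling.

\begin{lemma}[Uniform small sets]\label{lem:small}
For every $R>0$ there is $c_R>0$ such that
\[
|\Pt_6^\eps\Phi(X)-\Pt_6^\eps\Phi(\hat X)|\le2-c_R
\]
whenever $\eps\in(0,1]$, $V(X),V(\hat X)\le R$ and $\sup|\Phi|\le1$.
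\end{lemma}

We use the Harris theorem of \cite{HM11}, in the form given in \cite[Section 2.3]{BL}.

\begin{lemma}[Harris]\label{lem:harris}
Let $\Pt$ be a Markov operator on a Polish space, and let $V\ge0$ be continuous with $\Pt V\le\frac12V+\bar b$, where $\bar b\ge1$. Suppose that for some $c>0$ one has $|\Pt\Phi(X)-\Pt\Phi(\hat X)|\le2-c$ whenever $V(X)+V(\hat X)\le10\bar b$ and $\sup|\Phi|\le1$. Then $\Pt$ has a unique stationary measure $\mu$, and $\|\Pt^n\Phi-\mu(\Phi)\|_V\le Ce^{-\gamma n}\|\Phi-\mu(\Phi)\|_V$ with $C,\gamma>0$ depending only on $\bar b$ and $c$.
\end{lemma}

\begin{proof}[Proof of \eqref{eq:gap}]
By \eqref{eq:drift}, there are $T\ge6$ and $\bar b$, independent of $\eps$, with $\Pt_T^\eps V\le\frac12V+\bar b$. Lemma~\ref{lem:small}, applied to $\Pt^\eps_{T-6}\Phi$, verifies the other hypothesis of Lemma~\ref{lem:harris}. The stationary measure of $\Pt^\eps_T$ is unique, so it is stationary for the whole semigroup. This proves \eqref{eq:gap} at multiples of $T$. The remaining times follow because $\|\Pt_t^\eps\Phi\|_V\lesssim\|\Phi\|_V$, again by \eqref{eq:drift}.
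\end{proof}

\section{Uniform inequalities for the linearized Euler operator}

\subsection{Notation and absence of neutral modes}

We use the Mercator coordinate $y\in\R$, defined by $z=\tanh y$, and we put $a=1-z^2$. The area element is $a\,dy\,d\phi$ and $\Delta=a^{-1}(\partial_y^2+\partial_\phi^2)$. Consider a single mode $w(y)e^{im\phi}$ with $m\ne0$, and suppress the factor $e^{im\phi}$. Then
\begin{equation}\label{eq:merc}
\|w\|^2=2\pi\int a|w|^2dy,\qquad\|\nabla w\|^2=2\pi\int\big(|\partial_yw|^2+m^2|w|^2\big)dy .
\end{equation}
Put $F=aw$ and $\GG=(m^2-\partial_y^2)^{-1}$, so that $T_\Omega w=Uw-b\,\GG F$. The operator $\GG$ is convolution with $e^{-|my|}/(2|m|)$, and $0\le\GG\le m^{-2}$ on $L^2(dy)$. The mode belongs to $\HH$ exactly when
\begin{equation}\label{eq:orth}
|m|\ge2\qquad\text{or}\qquad\int F\sqrt a\,dy=0 .
\end{equation}

\begin{lemma}\label{lem:modes}
Let $m\ne0$ and $c\in\R$. If $F\in L^2(dy)$ satisfies \eqref{eq:orth} and $(U_*-c)F=ab_*\GG F$, then $F=0$.
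\end{lemma}

\begin{proof}
Define $y_0$ by $\tanh y_0=1/\alpha$, and set
\[
\zeta=\tanh(y-y_0)=\frac{\alpha z-1}{\alpha-z},\qquad\varphi_0=\sech(y-y_0).
\]
Direct computation gives $U_*=(\alpha+\zeta)/(\alpha^2-1)$ and $ab_*=2U_*\varphi_0^2$. Hence $\varphi=\GG F\in H^2(\R)$ satisfies
\begin{equation}\label{eq:ray}
-\partial_y^2\varphi+m^2\varphi=F=\Theta\varphi\quad\text{a.e.},\qquad\Theta=\frac{2U_*}{U_*-c}\,\varphi_0^2 .
\end{equation}
Note that $U_*>0$ and $\partial_yU_*>0$.

\textbf{Case 1: $c\ge\sup U_*$.} Then $\Theta<0$, and pairing \eqref{eq:ray} with $\bar\varphi$ gives $\varphi=0$.

\textbf{Case 2: $U_*=c$ at a point $y_c\in\R$.} Since $\Theta\varphi\in L^2$, we have $\varphi(y_c)=0$. On $(-\infty,y_c)$ we have $\Theta<0$, so the same pairing shows that $\varphi$ vanishes there. As $\varphi\in C^1$, also $\partial_y\varphi(y_c)=0$. On bounded intervals to the right of $y_c$,
\[
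|\partial_y^2\varphi(y)|\le\frac{C|\varphi(y)|}{y-y_c}\le C\sup_{[y_c,y]}|\partial_y\varphi| .
\]
Gr\"onwall's lemma gives $\varphi=0$.

\textbf{Case 3: $c\le\inf U_*=1/(\alpha+1)$.} The bounded function $\Theta-2\varphi_0^2=2c\varphi_0^2/(U_*-c)$ has the sign of $c$. When $c>0$ it is at most $2(\alpha-1)(1-\zeta)\le2/5$. The P\"oschl--Teller operator $-\partial_y^2-2\varphi_0^2$ has spectrum $\{-1\}\cup[0,\infty)$, with ground state $\varphi_0$. If $\varphi\ne0$, then $-m^2$ is an eigenvalue of $-\partial_y^2-\Theta$.

For $c<0$ this is impossible, because all eigenvalues exceed $-1$. For $c>0$, the min-max principle gives one eigenvalue in $[-7/5,-1)$ and places the rest of the spectrum in $[-2/5,\infty)$, so it is again impossible. For $c=0$ we must have $|m|=1$ with $F$ a nonzero multiple of $\varphi_0^3$, which contradicts \eqref{eq:orth}.
\end{proof}

\subsection{Time-independent inequality}

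\begin{proof}[Proof of Lemma~\ref{lem:static}]
By orthogonality and H\"older's inequality in $m$, it suffices to prove \eqref{eq:static} for a single mode, uniformly in $m\neq0$. Put $c=-\tau/m$ and $r=(T_\Omega-c)w$, so that $(L_\Omega+i\tau)w=imr$.

\textbf{Step 1: a commutator identity.} Let $v=\sqrt{a/b}\,w$. Then $F=\sqrt{ab}\,v$ and
\[
\sqrt{a/b}\;r=(U-c)v-\sqrt{ab}\,\GG F .
\]
Multiply by $-2\partial_y\bar v$, integrate in $y$ and take real parts. We have $\re\int\partial_y\bar F\,\GG F\,dy=0$, and
\[
\sqrt{ab}\,\partial_yv=\partial_yF-\tfrac12kF,\qquad k=\partial_y\log(ab)=-2z+ab'/b .
\]
Using $\partial_yU=aU'$ and \eqref{eq:merc}, we obtain
\begin{equation}\label{eq:virial}
\int\frac{U'}b|F|^2dy-\re\int k\bar F\,\GG F\,dy=-2\re\int\sqrt{a/b}\;r\,\partial_y\bar v\,dy\le C\|r\|\,\|w\|_1 .
\end{equation}

\textbf{Step 2: compactness.} We claim that, for $\kappa_0$ small,
\begin{equation}\label{eq:claim}
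\|F\|_{L^2(dy)}^2\lesssim\|r\|\,\|w\|_1 .
\end{equation}
Otherwise there are $\Omega_n\to\Omega_*$ in $C^3$ and $m_n,c_n,w_n$ with $\|F_n\|_{L^2(dy)}=1$ and $\|r_n\|\,\|w_n\|_1\to0$. Since $\|w_n\|_1\gtrsim1$, we have $\|r_n\|\to0$. The coefficients in \eqref{eq:virial} converge uniformly, so
\begin{equation}\label{eq:virial2}
\int\frac{U_*'}{b_*}|F_n|^2dy\le\re\int k_*\bar F_n\,\GG F_n\,dy+o(1).
\end{equation}
The weight $U_*'/b_*=(\alpha-z)/(2\alpha^2-2)$ exceeds $1/5$ everywhere and exceeds $5/2$ for $y\le0$. Since $\GG\le m_n^{-2}$, the $m_n$ are bounded. The identity
\[
(U_n-c_n)F_n-ab_n\GG F_n=ar_n
\]
shows that the $c_n$ are bounded too. Pass to a subsequence along which $m_n=m$, $c_n\to c$ and $F_n\rightharpoonup F$ in $L^2(dy)$. The limit satisfies the hypotheses of Lemma~\ref{lem:modes}, so $F=0$.

Now $k_*+2\sgn y\in L^2(dy)$, so $(k_*+2\sgn y)\GG$ is Hilbert--Schmidt. We may therefore replace $k_*$ by $-2\sgn y$ in \eqref{eq:virial2}. Writing $F_n^\pm=F_n\mathbf 1_{\pm y>0}$, the right-hand side becomes
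\[
2\int\bar F_n^-\GG F_n^-dy-2\int\bar F_n^+\GG F_n^+dy+o(1)\le2\int_{y<0}|F_n|^2dy+o(1).
\]
It follows that $1/5\le o(1)$. This contradiction proves \eqref{eq:claim}.

\textbf{Step 3: interpolation.} By \eqref{eq:merc} and Cauchy--Schwarz, $\|w\|^2\lesssim\|F\|_{L^2(dy)}\|w\|_1$. Together with \eqref{eq:claim}, this gives $\|w\|\lesssim\|r\|^{1/4}\|w\|_1^{3/4}$. The operators $T_\Omega$ are bounded in the $H^1$ and $H^{-1}$ norms by some constant $C'$. If $|c|\le C'+1$, then $\|r\|^2\le\|r\|_{-1}\|r\|_1\lesssim\|r\|_{-1}\|w\|_1$, and \eqref{eq:static} follows. If $|c|>C'+1$, then $\|w\|_{-1}\le\|r\|_{-1}$, and we use $\|w\|\le\|w\|_1^{7/8}\|w\|_{-1}^{1/8}$.

\textbf{Step 4: invertibility.} Polarizing \eqref{eq:cons} shows that $L_\Omega w$ is orthogonal to $x_1,x_2,x_3$. Hence $T_\Omega$ preserves $\HH_{\ne}$. On this space, $T_{\Omega_*}$ is a compact perturbation of the compression of $U_*$, which is coercive. It is injective by Lemma~\ref{lem:modes} with $c=0$, and is therefore invertible. After decreasing $\kappa_0$, the same holds uniformly for $\Omega\in\UU$. The $H^1$ bound follows from $w=U^{-1}(T_\Omega w-b\Delta^{-1}w)$.
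\end{proof}

\subsection{Inequality for spaces involving time}

\begin{proof}[Proof of Lemma~\ref{lem:obs}]
Fix a real $\vartheta\in C_c^\infty(-1,1)$ with $\int\vartheta^2=1$. For $t'\in I$ at distance at least $\sqrt\eps$ from $\partial I$, let $\vartheta_{t'}(t)=\eps^{-1/4}\vartheta((t-t')/\sqrt\eps)$. Then, on the whole time axis,
\[
(\eps\partial_t+L_{\Omega(t')})(\vartheta_{t'}w_{\ne})=\vartheta_{t'}F_{\ne}+\vartheta_{t'}(L_{\Omega(t')}-L_{\Omega(t)})w_{\ne}+\eps\dot\vartheta_{t'}w_{\ne}.
\]
On the support of $\vartheta_{t'}$ we have $\|(L_{\Omega(t')}-L_{\Omega(t)})w_{\neq}\|\lesssim\sqrt\eps\,\|w\|_1$. The norm of the right-hand side in $L^2(dt\,dt';H^{-1})$ is therefore at most $\|F_{\ne}\|_{L^2H^{-1}}+C\sqrt\eps\,\|w\|_E$.

Take the Fourier transform in $t$, apply \eqref{eq:static} at each frequency, square, and integrate in the frequency and in $t'$. The function $\int\vartheta_{t'}(t)^2dt'$ is at most one, and it equals one at distance at least $2\sqrt\eps$ from $\partial I$. H\"older's inequality and Plancherel's theorem give the stated bound on that part of $I$. The rest of $I$ contributes at most $2\eps^{1/4}\|w\|_E$, which also obeys the bound.
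\end{proof}

\section{Uniform estimates near the vortex}

\subsection{Arnold's functional}

\begin{proof}[Proof of Lemma~\ref{lem:arnold}]
Extend $\Omega(t,\cdot)$ to a $C^1$ function on $\R$ that is affine outside $[-1,1]$. Let $u\mapsto Y(t,u)$ be its inverse. Then $Y_u=1/b(t,Y)$ is bounded above and below. Both $Y_u$ and $Y_t=-(\partial_t\Omega/b)(t,Y)$ are globally Lipschitz in $u$. Define
\[
\mathcal A=\int\Psi(t,z,\eta),\qquad\Psi(t,z,\eta)=\int_0^\eta\big(Y(t,\Omega(t,z)+u)-z\big)\,du .
\]
The inner integrand vanishes at $u=0$ for all $t$, and so does its time derivative. Hence $\Psi$ is comparable to $\eta^2$ and $|\partial_t\Psi|\lesssim\eta^2$. Moreover, $\xi=\partial_\eta\Psi=Y(t,\Omega+\eta)-z$ satisfies
\[
|\xi|\lesssim|\eta|,\qquad|\xi-\eta/b|\lesssim\eta^2,\qquad|\nabla\xi-Y_u(t,\Omega+\eta)\nabla\eta|\lesssim|\eta| .
\]
Since $L_\Omega\eta+B(\eta,\eta)=B(\Omega+\eta,\Omega+\eta)$, this term is orthogonal to $\xi$ by \eqref{eq:cons}. Therefore
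\[
\dot{\mathcal A}=\int\partial_t\Psi-\brak{\nabla\xi,\nabla\eta}+\brak{\xi,Z\eta+S}\le-c\|\nabla\eta\|^2+C\|\eta\|\,\|\eta\|_1+\brak{S,\eta/b}.
\]
Young's inequality completes the proof.
\end{proof}

\subsection{The work done by the force}

\begin{proof}[Proof of Lemma~\ref{lem:stab}]
We have $\Pi S=0$ and $\|S\|_{L^\infty}+\|S\|_1\lesssim1$. All other terms of \eqref{eq:eta} are orthogonal to $x_1,x_2,x_3$, so $S\in\HH_{\ne}$. By Lemma~\ref{lem:static} we may define
\[
g=b^{-1}T_\Omega^{-1}\partial_\phi^{-1}S,\qquad\text{so that}\qquad L_\Omega(bg)=S,\quad\|g\|_1\lesssim1 .
\]
The processes $\tilde f$ and $O^{-1}\dot O$ have It\^o differentials with bounded coefficients. Also $b$, $b^{-1}$ and $T_\Omega^{-1}$ have bounded time derivatives in the $L^2$ operator norm. Hence $dg=g_1\,dt+g_2\,dW$ in $L^2$, with $\|g_1\|+\|g_2\|_{HS}\le C(D)$. If $f_2=0$, then $g_2=0$.

By \eqref{eq:skew}, $\brak{S,\eta/b}=-\brak{g,L_\Omega\eta}$ and $\brak{g,S}=0$. Substituting for $L_\Omega\eta$ from \eqref{eq:eta} gives
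\[
\brak{S,\eta/b}\,dt=\eps\,d\brak{g,\eta}+dN+\Big(\brak{g,B(\eta,\eta)-\eps\Delta\eta-\eps Z\eta}-\eps\brak{g_1,\eta}\Big)dt,
\]
where $N_t=-\eps\int_\sigma^t\brak{\eta,g_2\,dW}$. The last bracket is at most $C(\|\eta\|+\eps)\|\eta\|_1$.

The quadratic variation of $N$ satisfies $[N]_t\le C\eps^2\int_\sigma^t\|\eta\|^2$. By the exponential martingale inequality, outside an event of probability at most $e^{-\delta^2/\eps^2}$ we have, for all $t$,
\[
N_t\le\delta^2+\frac{[N]_t}{2\eps^2}\le\delta^2+C\int_\sigma^t\|\eta\|^2 .
\]
Finally, $\eps|\brak{g,\eta}|\le\frac12\mathcal A+C\eps^2$. Integrating \eqref{eq:arnold} and using Young's inequality and $\eps\le\delta$, we find
\[
\|\eta(t)\|^2+\int_\sigma^t\|\eta\|_1^2\le C\Big(\|\eta(\sigma)\|^2+\delta^2+\int_\sigma^t\|\eta\|^2\Big).
\]
The result follows from Gr\"onwall's lemma.
\end{proof}

\subsection{The iteration}

By Markov's inequality for polynomials, the normalized zonal harmonic of degree $l$ has $C^3$ norm $O((1+l)^{13/2})$. By Cauchy--Schwarz, a zonal function $w$ therefore satisfies
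\begin{equation}\label{eq:bern}
\|w\|_{C^3}\lesssim\|w\|_8,\qquad\text{and}\qquad\|w\|_{C^3}\lesssim l^7\|w\|\ \text{ if $w$ has degree at most $l$, where $l\ge1$.}
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:lam}]
Constants in this proof may depend on $D$, but not on $\kappa$ or $K$.

\textbf{Step 1: the first companion.} Let $\Omega^0$ solve $\partial_t\Omega^0=\Delta\Omega^0+\Pi\tilde f$ with $\Omega^0(0)=\Omega_*+c'z$, where $c'=O(\kappa)$ is chosen so that $\int z\,\Omega^0(0)=|M(0)|$. Since $|O-\mathrm{Id}|\lesssim\kappa$, we have $\|\tilde f+\Delta\Omega_*\|_8\lesssim\kappa$. Duhamel's formula and \eqref{eq:bern} give $\sup_t\|\Omega^0-\Omega_*\|_{C^3}\lesssim\kappa$. Thus $\Omega^0$ is a companion from $t_0=0$ when $\kappa$ is small, and
\[
\|\tilde\omega(0)-\Omega^0(0)\|\le\delta_0:=C\kappa\le1 .
\]
Put $\delta_n=2^{-n}\delta_0$, and let $n_*$ be the least $n\ge0$ with $\delta_n\le K\eps$. For $n<n_*$ define $\theta_n=(\delta_n+\eps/\delta_n)^{1/8}$. Summing two geometric series gives
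\begin{equation}\label{eq:sum}
\sum_{n<n_*}\theta_n\lesssim\kappa^{1/8}+K^{-1/8}.
\end{equation}
By the choice of $\kappa$ and $K_0$, this sum is as small as we wish.

\textbf{Step 2: correcting the profile.} Let $n<n_*$. Suppose that $\Omega^n$ is a companion from a stopping time $t_n$, and put $\eta^n=\tilde\omega-\Omega^n$. Let $\Pi_n$ be the projection onto zonal harmonics of degree at most $1/\theta_n$. Let $t_{n+1}$ be the first time in $[t_n,t_n+\theta_n]$ at which
\begin{equation}\label{eq:good}
\|(1-\Pi_n)\eta^n\|\le\delta_{n+1}\qquad\text{and}\qquad\|\eta^n\|\le2C_1\delta_n,
\end{equation}
and set
\[
\Omega^{n+1}(t)=\Omega^n(t)+e^{(t-t_{n+1})\Delta}\Pi_n\eta^n(t_{n+1}),\qquad t\ge t_{n+1}.
\]
If there is no such time, put $t_{n+1}=t_n+\theta_n$ and $\Omega^{n+1}=\Omega^n$.

The correction lies in $\HH$ and solves the heat equation. By \eqref{eq:bern}, its $C^3$ norm is at most $C\theta_n^{-7}\delta_n\le C\theta_n$. By \eqref{eq:sum}, every $\Omega^n$ therefore stays in $\UU$, and $t_{n_*}\le1$. The equation for $\Omega^n$ and \eqref{eq:bern} then bound $\|\partial_t\Omega^n\|_{C^1}$ by an absolute constant. So each $\Omega^n$ is a companion.

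\textbf{Step 3: each correction succeeds.} Suppose that $\|\eta^n(t_n)\|\le\delta_n$, and let $I=[t_n,t_n+\theta_n]$. Outside the exceptional event of Lemma~\ref{lem:stab} with $\delta=\delta_n$, we have $\|\eta^n\|_{E(I)}\le2C_1\delta_n$. Apply Lemma~\ref{lem:obs} with
\[
F=\eps(\Delta\eta^n+Z\eta^n+S)-B(\eta^n,\eta^n).
\]
By \eqref{eq:bil}, $\|F\|_{L^2H^{-1}}\lesssim\eps+\delta_n^2=\theta_n^8\delta_n$. Also $\sqrt\eps\le\theta_n^8$. Hence $|\eta^n_{\ne}|_I\lesssim\theta_n\delta_n$, and
\[
|(1-\Pi_n)\eta^n|_I\le|\eta^n_{\ne}|_I+\theta_n\|\eta^n\|_{L^2(I;H^1)}\lesssim\theta_n\delta_n .
\]
Since $|I|=\theta_n$, at some time in $I$ we have $\|(1-\Pi_n)\eta^n\|\le C\theta_n^{1/2}\delta_n\le\delta_{n+1}$. Thus \eqref{eq:good} is attained, and $\|\eta^{n+1}(t_{n+1})\|\le\delta_{n+1}$.

By induction, $\|\eta^{n_*}(t_{n_*})\|\le K\eps$ outside the union of these exceptional events. One more use of Lemma~\ref{lem:stab}, with $\delta=K\eps$, proves the estimate for $\Omega=\Omega^{n_*}$. The total exceptional probability is at most $e^{-K^2}+\sum_{j\ge0}e^{-4^jK^2}\le3e^{-K^2}$.
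\end{proof}

\section{Geometric ergodicity}\label{sec:coupling}

To match the time interval used above, in this section the process starts at time $-2$.

\subsection{Reaching the vortex}\label{sec:reach}

Fix a smooth path of profiles $\bar\Omega$ on $[-2,4]$ as follows. It vanishes near $t=-2$, is a multiple of $z$ on $[-2,-1]$, is a convex combination of $z$ and $\Omega_*$ on $[-1,0]$, and equals $\Omega_*$ on $[0,4]$. Put $\bar f=\partial_t\bar\Omega-\Delta\bar\Omega$. Every solution of \eqref{eq:NS} with $\sup_t\|f-\bar f\|_8\le1$ satisfies
\begin{equation}\label{eq:reach}
\|\omega(0)-\Omega_*\|\lesssim\|\omega(-2)\|+\sup_t\|f-\bar f\|_8 .
\end{equation}
Indeed, on $[-2,-1]$ we have $\brak{B(\omega,\omega),\omega-\bar\Omega}=0$ by \eqref{eq:cons}, so the plain $L^2$ estimate applies to $\omega-\bar\Omega$. On $[-1,0]$ we use Lemma~\ref{lem:arnold} with $\Omega=\bar\Omega$, $Z=0$ and $S=f-\bar f$.

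Let $D=\lambda(\|\Delta\Omega_*\|_8+2)+\|Q\|_{HS}$, and take $\kappa$ from Lemma~\ref{lem:lam}. Choose $0<\kappa_1\le\min(\kappa,1/3)$ so that the left side of \eqref{eq:reach} is at most $\kappa$ whenever the right side is at most $3\kappa_1$.

Now fix $R$ and initial states $X=(\omega_0,f_0)$, $\hat X=(\hat\omega_0,\hat f_0)$ with $V(X),V(\hat X)\le R$. The system is invariant under the change
\begin{equation}\label{eq:scale}
(\omega,f,f_\circ,Q,\eps)\mapsto A^{-1}(\omega,f,f_\circ,Q,\eps),\qquad A\ge1,
\end{equation}
which does not increase $\|Q\|_{HS}$. Taking $A=A(R)$ large, we may assume that $X$, $\hat X$ and $f_\circ$ have norm at most $\kappa_2$, where $\kappa_2\le\kappa_1/6$ is as small as we wish. From now on constants may depend on $R$.

Consider the event $\mathcal E_0=\{\sup_{[-2,4]}\|f-\bar f\|_8<\kappa_1\}$. The force $f$ differs from the stochastic convolution $\int_{-2}^te^{-(t-t')\Lambda}Q\,dW(t')$ by at most $3\kappa_2$ in $H^8$. By Assumption~\ref{as:nondeg}, $\bar f$ lies in the Cameron--Martin space of this centered Gaussian process, hence in its support. Therefore
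\[
\PP(\mathcal E_0)\ge p>0,
\]
with $p$ independent of $X$ and $\eps$. Fix $K\ge K_0$ with $7e^{-K^2}\le p/2$.

In the construction that follows, we replace $f-\bar f$ by the same process stopped when its $H^8$ norm reaches $\kappa_1$. This changes nothing on $\mathcal E_0$, and it makes $(\omega,f)$ a $(\kappa,D)$-admissible solution on $[0,4]$.

\subsection{Exact coupling}

Fix a smooth nonincreasing function $\chi$, equal to $1$ on $(-\infty,1/3]$ and to $0$ on $[2/3,\infty)$. For $I=[t_0,t_0+\tau]$ with $\tau\le1$, and for $w\in L^2_0$, put
\[
\chi_I(t)=\chi\Big(\frac{t-t_0}\tau\Big),\qquad h_{I,w}(t)=\dot\chi_I(t)\,e^{(t-t_0)\Delta}w .
\]
The source $h_{I,w}$ steers the heat equation from $w$ to zero, along the path $\chi_Ie^{(t-t_0)\Delta}w$. By parabolic smoothing,
\begin{equation}\label{eq:cost}
\int_I\|h_{I,w}\|\le\|w\|,\qquad\|\partial_th_{I,w}\|_s+\|h_{I,w}\|_{s+2}\lesssim\tau^{-2-s/2}\|w\| .
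\end{equation}
Since $\dot O$ is bounded, the same bounds hold in the fixed frame for a control that equals $h_{I,w}$ in the moving frame.

\begin{proof}[Proof of Lemma~\ref{lem:small}]
We construct an adapted control $h$ with $h(-2)=\hat f_0-f_0$. Let $\hat\omega$ solve \eqref{eq:NS} with data $\hat\omega_0$ and force $f+h$, and put $\rho=\hat\omega-\omega$. Our goal is an event $\mathcal E\subset\mathcal E_0$ with $\PP(\mathcal E)\ge p/2$ on which
\begin{equation}\label{eq:goal}
\rho(4)=0,\qquad h(4)=0,\qquad\sup_t\|(\partial_t+\Lambda)h\|_s\le C .
\end{equation}
Steps 2 and 3 are used only when $\eps\le\eps_0$, with $\eps_0$ fixed in Step 3. When $\eps>\eps_0$, we take $h=0$ on $[-1,3]$ and $\mathcal E=\mathcal E_0$.

\textbf{Step 1: matching the forces and angular momenta.} On $I=[-2,-1]$ let
\[
h=\chi_Ie^{-(t+2)\Lambda}(\hat f_0-f_0)+\dot\chi_I\,\ell\cdot x .
\]
Since \eqref{eq:M} is linear and $\int e^{2t}\dot\chi_I\,dt\ne0$, there is a deterministic $\ell\in\R^3$ with $|\ell|\lesssim\kappa_2$ for which the two angular momenta agree at time $-1$. For $\kappa_2$ small we have $\|h\|_8\le\kappa_1$. The last bound in \eqref{eq:goal} holds on $I$, because $\beta>0$ and $\dot\chi_I$ vanishes near $-2$.

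Set $h=0$ on $[-1,1]$. The controls in Steps 2 and 3 take values in $\HH$. The two solutions thus have the same angular momentum, and the same moving frame, throughout $[0,3]$. We carry out these two steps in that frame and omit the tildes.

\textbf{Step 2: matching the profiles.} By \eqref{eq:reach}, Lemma~\ref{lem:lam} applies to $\omega$, and also to $\hat\omega$ continued without control. Let $\Omega$ and $\hat\Omega$ be the resulting companions. Then $w=\hat\Omega(1)-\Omega(1)$ is zonal, lies in $\HH$, and has $\|w\|\lesssim1$. Moreover $\hat\Omega-\Omega=e^{(t-1)\Delta}w$.

On $I=[1,2]$ take $h=h_{I,w}$. The path $\Omega^\sharp=(1-\chi_I)\Omega+\chi_I\hat\Omega$ is a slow profile, since $\UU$ is convex, and it solves $\partial_t\Omega^\sharp=\Delta\Omega^\sharp+\Pi f+h$. Hence $\hat\omega-\Omega^\sharp$ solves \eqref{eq:eta} and \eqref{eq:S} with the profile $\Omega^\sharp$. We apply Lemma~\ref{lem:stab} to it with $\sigma=1$ and $\delta=K\eps$, extending $h$ by zero for this purpose.

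Let $\mathcal E$ be $\mathcal E_0$ minus the three exceptional events of this step. Then $\PP(\mathcal E)\ge p-7e^{-K^2}\ge p/2$. Put $\eta=\omega-\Omega$. Since $\Omega^\sharp(2)=\Omega(2)$, on $\mathcal E$ we have
\begin{equation}\label{eq:close}
\|\eta\|_{E([1,4])}+\|\rho(2)\|\le C_2\eps,
\end{equation}
where $C_2$ now includes the fixed factor $K$. The estimates in Steps 3 and 4 are pathwise on $\mathcal E$.

\textbf{Step 3: gaining powers of $\eps$.} Divide $[2,3]$ into $J$ intervals of length $\tau=1/J$. On each such interval $I=[t_0,t_0+\tau]$ take $h=h_{I,w}$ with $w=\Pi\rho(t_0)$. Then $\rho\in\HH$ and
\[
\partial_t\rho+\eps^{-1}L_\Omega\rho=\Delta\rho+Z\rho+h-\eps^{-1}\mathcal N,\qquad\mathcal N=B(\eta+\rho,\rho)+B(\rho,\eta).
\]
Assume inductively that $d:=\|\rho(t_0)\|\le C_2\eps$. Pair the equation with $\rho/b$ and use \eqref{eq:skew}, \eqref{eq:bil} and \eqref{eq:close}. On any subinterval $[t_1,t_2]\subset I$ this gives
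\begin{equation}\label{eq:rho}
\|\rho\|_E\lesssim\|\rho(t_1)\|+\int_{t_1}^{t_2}\|h\|+\tau^{1/4}\big(1+\eps^{-1}\|\rho\|_E\big)\|\rho\|_E,
\end{equation}
with a constant independent of $J$. Fix $J\ge40(8+2s)$ so large that a continuity argument absorbs the last term. Then $\|\rho\|_{E(I)}\lesssim d$ and $\|\mathcal N\|_{L^2H^{-1}}\lesssim\eps d$. Since $h$ is zonal, Lemma~\ref{lem:obs} yields
\begin{equation}\label{eq:rhone}
|\rho_{\ne}|_I\lesssim\eps^{1/16}d .
\end{equation}

The zonal remainder $q=\Pi\rho-\chi_Ie^{(t-t_0)\Delta}w$ vanishes at $t_0$. Recall that $\Pi Z\Pi=0$, and that $\Pi B$ vanishes if either argument is zonal. Thus
\[
\partial_tq-\Delta q=\Pi Z\rho_{\ne}-\eps^{-1}\Pi\big(B(\eta+\rho,\rho_{\ne})+B(\rho_{\ne},\eta)\big).
\]
By \eqref{eq:rhone} and the first bound in \eqref{eq:bil}, the right-hand side is $O(\eps^{1/32}d)$ in $L^2(I;H^{-1})$. Hence $\sup_I\|q\|\lesssim\eps^{1/32}d$.

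On the last third of $I$ we have $h=0$ and $\rho=q+\rho_{\ne}$. At some time $t_1$ there, we therefore have $\|\rho(t_1)\|\lesssim\eps^{1/32}d$. Applying \eqref{eq:rho} from $t_1$, we obtain
\[
\|\rho(t_0+\tau)\|\le C\eps^{1/32}d\le\eps^{1/40}d
\]
for $\eps\le\eps_0$, if $\eps_0$ is small. This closes the induction, and after $J$ intervals
\begin{equation}\label{eq:tiny}
\|\rho(3)\|\lesssim\eps^{8+2s}.
\end{equation}
By \eqref{eq:cost}, the controls of Steps 2 and 3 obey the bound in \eqref{eq:goal}. When $\eps>\eps_0$, the estimate \eqref{eq:tiny} follows directly from \eqref{eq:enst}.

\textbf{Step 4: removing the remainder.} Return to the fixed frame. Starting from $t_1=3$, take consecutive intervals $I_j=[t_j,t_{j+1}]$ of lengths $(c_0\eps2^{-j})^4$, $j\ge1$, where $c_0\le1$ is small. They accumulate at a time $t_\infty<4$. This use of shrinking intervals is in the spirit of Lebeau and Robbiano \cite{LR}.

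On $I_j$ take $h=h_{I_j,\rho(t_j)}$. The function $q=\rho-\chi_{I_j}e^{(t-t_j)\Delta}\rho(t_j)$ vanishes at $t_j$ and solves
\[
\partial_tq-\Delta q=-\eps^{-1}\big(B(\omega+\rho,\rho)+B(\rho,\omega)\big).
\]
By \eqref{eq:enst}, $\|\omega\|_E\lesssim1$. So \eqref{eq:bil} gives
\[
\|q\|_E\lesssim c_02^{-j}(1+\|\rho\|_E)\|\rho\|_E,\qquad\|\rho\|_E\lesssim\|q\|_E+\|\rho(t_j)\| .
\]
For $c_0$ small, continuity and induction give $\|\rho(t_{j+1})\|\le\|q\|_{E(I_j)}\le2^{-j}\|\rho(t_j)\|$. By \eqref{eq:cost} and \eqref{eq:tiny}, on $I_j$ we have
\[
\|\partial_th\|_s+\|h\|_{s+2}\lesssim2^{(8+2s)j-j(j-1)/2}.
\]
The right side is bounded and tends to zero. Thus $\rho$ and $h$ both vanish at $t_\infty$. Setting $h=0$ afterwards proves \eqref{eq:goal}.

\textbf{Step 5: change of measure.} We finish with a standard Girsanov argument (cf.\ \cite{KS}). Let $v=Q^{-1}(\partial_t+\Lambda)h$. This process is adapted, and by \eqref{eq:goal} there is a constant $C_3$ with $\int_{-2}^4\|v\|^2<C_3$ on $\mathcal E$. Set $v$ to zero once $\int_{-2}^t\|v\|^2$ reaches $C_3$; this changes nothing on $\mathcal E$.

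Let $X_t$ be the solution of the unstopped system \eqref{eq:NS}--\eqref{eq:OU} from $X$ driven by $W$. Let $\hat X_t$ be the solution from $\hat X$ driven by $\hat W=W+\int v\,dt$. On $\mathcal E$ the force in $\hat X_t$ is $f+h$, so $\hat X_4=X_4$ there. By Girsanov's theorem, $\hat W$ is a Wiener process under the measure $\mathcal D\,d\PP$, where
\[
\mathcal D=\exp\Big(-\int\brak{v,dW}-\frac12\int\|v\|^2dt\Big),\qquad\E\,\mathcal D^{-1}\le e^{C_3}.
\]
For every Borel set $\Gamma\subset\mathcal X$, the Cauchy--Schwarz inequality now gives
\[
\Pt^\eps_6(X,\Gamma)+\Pt^\eps_6(\hat X,\Gamma^c)\ge\E\big[\mathbf 1_{\mathcal E}\min(1,\mathcal D)\big]\ge\frac{\PP(\mathcal E)^2}{\E\max(1,\mathcal D^{-1})}\ge\frac{p^2}{4(1+e^{C_3})} .
\]
This proves the lemma, with $c_R$ equal to twice the last quantity.
\end{proof}

\subsection{Optimality and proof of Theorem~\ref{thm:mass}}

\begin{proof}[End of the proof of Theorem~\ref{thm:gap}]
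Let $\Phi(\omega,f)=\int z\,\omega$, which satisfies $\|\Phi\|_V<\infty$. By \eqref{eq:M},
\[
\Pt^\eps_t\Phi(z,0)-\Pt_t^\eps\Phi(0,0)=\frac{4\pi}3e^{-2t}.
\]
Hence \eqref{eq:gap} forces $\gamma\le2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mass}]
By \eqref{eq:drift}, $\mu_\eps(V)\lesssim1$. So there is $R$ with $\mu_\eps\{V\le R\}\ge1/2$ for all $\eps$. Start from any state in this set and apply Section~\ref{sec:reach} and Lemma~\ref{lem:lam}, taking $A$ so large that $A\|\Omega\|\ge1$ for all $\Omega\in\UU$. After undoing \eqref{eq:scale}, the vorticity six time units later is within $C\eps$ of $\mathcal S$ with probability at least $p/2$. Stationarity gives the first assertion with $c=p/4$.

By \eqref{eq:enst} and stationarity, $\int\|\nabla\omega\|^2d\mu_\eps\lesssim1$, which gives tightness. By the portmanteau theorem, $\mu_0\{\operatorname{dist}(\omega,\mathcal S)\le r\}\ge c$ for every $r>0$, so $\mu_0(\mathcal S)\ge c$. Finally, the harmonics of degrees one and two form an eight-dimensional space. The projection of $\mathcal S$ to this space is parametrized by an axis and two amplitudes, and so it is Lebesgue null.
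\end{proof}

\appendix
\section{Well-posedness and moment bounds}\label{sec:app}

Let $\omega(0)\in L_0^2$ and $f\in L^2_{\rm loc}([0,\infty);L_0^2)$. By \eqref{eq:bil} and the contraction principle, \eqref{eq:NS} has a unique local solution in $C_tL^2\cap L^2_tH^1$, which depends continuously on the data and the force. By \eqref{eq:cons} and the inequality $\|\nabla\omega\|^2\ge2\|\omega\|^2$,
\begin{equation}\label{eq:enst}
\frac d{dt}\|\omega\|^2+\|\nabla\omega\|^2\le\|f\|^2,
\end{equation}
so the solution is global. It satisfies $\partial_t\omega\in L_t^2H^{-1}$. The chain rule for $\mathcal A$ and the product rule for $\brak{g,\eta}$ are therefore justified by projecting $\eta$ onto finitely many harmonics and passing to the limit.

Under Assumption~\ref{as:reg}, equation \eqref{eq:OU} defines a Markov process with continuous paths in $H^8_0$ (see \cite{DZ}), and
\[
\E\|f(t)-f_\circ\|_8^2\le e^{-2\lambda t}\|f(0)-f_\circ\|_8^2+C .
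\]
Solving \eqref{eq:NS} pathwise makes $(\omega,f)$ a Markov process on $\mathcal X$. Combining the last bound with \eqref{eq:enst} gives, uniformly in $\eps$,
\begin{equation}\label{eq:drift}
\Pt_t^\eps V\le Ce^{-ct}V+C .
\end{equation}

\end{document}
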